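\documentclass[10pt,a4paper,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\hcs}{h_{\mathrm{CS}}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rcp}{rcp}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Entropy of Binary Shifts Supported on Model Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

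\begin{abstract}
We determine all pairs of values which the Connes--St\o rmer entropy and Voiculescu's topological entropy take on binary shifts of the CAR algebra.
The examples come from bitstreams supported on model sets, whose Connes--St\o rmer entropy is read off from the Haar measure of the window.
The same construction shows that topological entropy is not additive under tensor products.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\textit{Binary shifts} go back to Powers \cite{Pow88} and have become standard test cases for entropy theory in operator algebras.
A \textit{bitstream} is a map $x:\Z\to\{0,1\}$ with $x(0)=0$ and $x(-n)=x(n)$.
It determines the universal unital $C^*$-algebra $\A_x$ generated by self-adjoint unitaries $s_i$ ($i\in\Z$) with
\[ s_is_j=(-1)^{x(i-j)}s_js_i, \]
and the automorphism $\alpha_x:s_i\mapsto s_{i+1}$.
If $x$ is aperiodic, i.e.\ not periodic, then $\A_x$ is the CAR algebra and $\alpha_x$ extends to the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$ (see \cite{Pri87}).
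We study the Connes--St\o rmer entropy $\hcs(\alpha_x)$ w.r.t.\ the trace \cite{CS75} and Voiculescu's topological entropy $\htop(\alpha_x)$ \cite{Voi95}.

Narnhofer, St\o rmer and Thirring \cite{NST95} found a bitstream with $\hcs(\alpha_x)=0$ and $\hcs(\alpha_x\otimes\alpha_x)=\log 2$, so that $\hcs$ is not additive.
Golodets and St\o rmer \cite{GS98} gave criteria for $\hcs(\alpha_x)$ to be $0$ or $\frac12\log2$.
For topological entropy, Voiculescu proved the inequality $\htop(\alpha\otimes\beta)\leq\htop(\alpha)+\htop(\beta)$, which Brown \cite{Bro99} extended to exact $C^*$-algebras.
Accounts of this work are given in \cite{Sto02} and \cite[Ch.\ 6 and 12]{NS06}.
It leaves two questions, which to our knowledge have remained open:
\begin{itemize}
\item Which values does the entropy of a binary shift take? In particular, can $\hcs(\alpha_x)$ lie strictly between $0$ and $\frac12\log 2$?
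\item Does $\htop(\alpha\otimes\beta)=\htop(\alpha)+\htop(\beta)$ always hold, as it does for commutative algebras?
\end{itemize}

Our approach to the first question is taken from the work of Drewlo \cite{Dre26} on subshifts, which builds on \cite{DI88,LS18}.
There, arrays are encoded by windows in a group compactification, and densities are bounded by Haar measures of closed sets.
Entropy then varies continuously as the window moves along a suitable path, and so takes all intermediate values.
We use the window to encode which generators are allowed to anticommute.

Let $H$ be a compact metrizable abelian group with normalized Haar measure $\nu$, and let $\tau:\Z\to H$ be a homomorphism with dense range.
In this article, a \textit{window} is a non-empty open set $W=-W\subseteq H\setminus\{0\}$.
Its \textit{model set} is $\Lambda(W)=\tau^{-1}(W)$.
We let
\begin{align*}
\underline{\kappa}(W)&=\sup\{\nu(A) : (A-A)\cap W=\emptyset\},\\
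\ol{\kappa}(W)&=\sup\{\min(\nu(A),\nu(B)) : (A-B)\cap W=\emptyset\},
\end{align*}
where $A$ and $B$ range over the non-empty compact subsets of $H$.
A bitstream is \textit{saturated} for $W$ if it vanishes outside $\Lambda(W)$ and contains certain finite test patterns, which are specified in Section~\ref{sec: cs}.
Such bitstreams exist for every window.

\begin{thm}\label{thm: window}
If $x$ is saturated for $W$, then
\[ \underline{\kappa}(W)\log 2\leq\hcs(\alpha_x)\leq\ol{\kappa}(W)\log 2. \]
If $H=\T=\mathbb{R}/\Z$ and $W$ is an open arc with midpoint $\frac12$, then $\hcs(\alpha_x)=\frac{1-\nu(W)}{2}\log 2$.
\end{thm}

Topological entropy is governed by a different quantity.
Let $c_n(x)$ be the nullity of the matrix $(x(i-j))_{0\leq i,j<n}$ over $\mathbb{F}_2$.

\begin{thm}\label{thm: formula}
For arbitrary bitstreams $x_1,\ldots,x_r$ one has
\[ \htop(\alpha_{x_1}\otimes\cdots\otimes\alpha_{x_r})=\frac{\log2}{2}\Big(r+\limsup_{n\to\infty}\frac1n\sum_{i=1}^r c_n(x_i)\Big). \]
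\end{thm}

The recurrence properties of a model set leave enough room to prescribe the nullities of a saturated bitstream.
This answers the first question for both entropies at once.

\begin{thm}\label{thm: range}
As $x$ ranges over the aperiodic bitstreams, the pair $(\hcs(\alpha_x),\htop(\alpha_x))$ ranges exactly over
\[ \big[0,\tfrac12\log2\big]\times\big[\tfrac12\log2,\log2\big]. \]
\end{thm}

The answer to the second question is negative.
This part rests on Theorem~\ref{thm: formula} and the construction, and does not need Theorem~\ref{thm: window}.

\begin{thm}\label{thm: additivity}
For every $r\geq2$ there are binary shifts $\alpha_1,\ldots,\alpha_r$ of the CAR algebra with
\[ \htop(\alpha_i)=\log2\quad(i=1,\ldots,r)\qquad\text{and}\qquad\htop(\alpha_1\otimes\cdots\otimes\alpha_r)=\tfrac{r+1}{2}\log2. \]
In particular, topological entropy is not additive under tensor products.
\end{thm}

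Lastly, the entropy in our examples need not come from a commutative subsystem.
Thus Sinai's factor theorem has no analogue for automorphisms of $\mathcal R$.

\begin{thm}\label{thm: sinai}
For every $h\in(0,\frac12\log2)$ there is a binary shift $\alpha$ of $\mathcal R$ with $\hcs(\alpha)=h$ such that
\[ \limsup_{n\to\infty}\|[\alpha^{qn}(b),b]\|_2>0 \]
for all $q\in\N$ and all self-adjoint $b\in\mathcal R\setminus\C1$.
In particular, no positive power of $\alpha$ has an invariant abelian subalgebra other than $\C1$.
\end{thm}

\textit{Structure of the article.}
Section~\ref{sec: prelims} collects the background on binary shifts, entropy and model sets.
The sequence of nullities is discussed in Section~\ref{sec: nullity}, and Theorem~\ref{thm: formula} is proved in Section~\ref{sec: top}.
Section~\ref{sec: cs} contains the proof of Theorem~\ref{thm: window}.
In Section~\ref{sec: construction} we construct the bitstreams and deduce the remaining three theorems.

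\section{Preliminaries}\label{sec: prelims}
\subsection{Binary shifts}
Fix a bitstream $x$ and write $\A=\A_x$, $\alpha=\alpha_x$.
Let $V=\mathbb{F}_2[z,z^{-1}]$ and let $V_n$ be the span of $1,z,\ldots,z^{n-1}$.
For $u=\sum_iu_iz^i\in V$ we put $\bar u=\sum_iu_iz^{-i}$.
If $u\neq0$, then $\deg u$ and $\ord u$ denote the largest and the smallest exponent in $u$.
The rule $\langle z^i,z^j\rangle=x(i-j)$ defines an alternating bilinear form on $V$, and
\begin{equation}\label{eq: form}
\langle z^ku,v\rangle=\sum_j(u\bar v)_j\,x(k+j).
\end{equation}
For $u=z^{i_1}+\cdots+z^{i_m}$ with $i_1<\cdots<i_m$, the \textbf{word} $w_u$ is $s_{i_1}\cdots s_{i_m}$ if this product is self-adjoint, and $\sqrt{-1}\,s_{i_1}\cdots s_{i_m}$ otherwise.
Words are self-adjoint unitaries with
\[ \alpha(w_u)=w_{zu},\qquad w_uw_v=(-1)^{\langle u,v\rangle}w_vw_u\in\C w_{u+v}. \]
There is a faithful invariant trace $\tr$ on $\A$ with $\tr(w_u)=0$ for $u\neq0$, and the words are orthonormal for it.

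Let $\A_n$ be the algebra generated by $s_0,\ldots,s_{n-1}$.
Let $R_n$ be the radical of the form restricted to $V_n$, so that $c_n=c_n(x)=\dim R_n$.
The \textbf{rank} of a finite-dimensional $C^*$-algebra is the dimension of a maximal abelian $*$-subalgebra.
Choosing a symplectic basis of $V_n$ gives
\begin{equation}\label{eq: structure}
\A_n\cong M_{2^{(n-c_n)/2}}\otimes\C^{2^{c_n}},\qquad\rank\A_n=2^{(n+c_n)/2}.
\end{equation}

\subsection{Connes--St\o rmer entropy and topological entropy}
Let $\eta(t)=-t\log t$.
For finite-dimensional subalgebras $N_1,\ldots,N_m$ of the weak closure of $\A$, with trace-preserving conditional expectations $E_{N_k}$, one defines
\[ \sH(N_1,\ldots,N_m)=\sup\Big(\sum_I\eta(\tr y_I)-\sum_{k=1}^m\sum_i\tr\eta\big(E_{N_k}y^{(k)}_i\big)\Big). \]
The supremum is over finite families $(y_I)_{I\in\N^m}$ of positive elements with sum $1$, and $y_i^{(k)}=\sum_{I:I_k=i}y_I$.
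Put $\sH(N;\alpha)=\lim_n\frac1n\sH(N,\alpha N,\ldots,\alpha^{n-1}N)$.
The \textbf{Connes--St\o rmer entropy} is $\hcs(\alpha)=\sup_N\sH(N;\alpha)$.
We use the following results of \cite{CS75}.
\begin{enumerate}
\item[(E1)] $\sH$ is symmetric, and it does not increase when an argument is omitted.
\item[(E2)] If $N_1,\ldots,N_j\subseteq N$, then $\sH(N_1,\ldots,N_m)\leq\sH(N,N_{j+1},\ldots,N_m)$.
\item[(E3)] $\sH(N)\leq\log\rank N$. If the $N_k$ are abelian and commute with each other, then $\sH(N_1,\ldots,N_m)=\sum_e\eta(\tr e)$, where $e$ runs over the atoms of the algebra they generate.
\item[(E4)] $\hcs(\alpha)=\sup_p\sH(\A_p;\alpha)$ (the Kolmogorov--Sinai theorem).
\end{enumerate}
If a state $\varphi$ on $N$ has density $\rho\in N$ w.r.t.\ $\tr$, we write $S(\varphi)=\tr(\rho\log\rho)$.
The function $S$ is non-negative, continuous and convex on the state space of $N$.
The next estimate is standard.

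\begin{lem}\label{lem: relative entropy}
For $N_1,\ldots,N_m\subseteq\A$ we have $\sH(N_1,\ldots,N_m)\leq\sup_\varphi\sum_kS(\varphi|_{N_k})$, where $\varphi$ ranges over the states of $\A$.
\end{lem}
\begin{proof}
For positive $y\neq0$ let $\varphi_y=\tr(y\,\cdot)/\tr y$.
Then $\eta(\tr y)-\tr\eta(E_Ny)=\tr(y)S(\varphi_y|_N)$.
By subadditivity of Shannon entropy and then by convexity of $S$, the expression in the definition of $\sH$ is at most
\[ \sum_k\sum_i\tr\big(y_i^{(k)}\big)S\big(\varphi_{y_i^{(k)}}|_{N_k}\big)\leq\sum_I\tr(y_I)\sum_kS(\varphi_{y_I}|_{N_k}).\qedhere \]
\end{proof}

Now let $\beta$ be an automorphism of a unital nuclear $C^*$-algebra $\mathcal D$, let $\Omega\subseteq\mathcal D$ be finite and let $\delta>0$.
Denote by $\rcp(\Omega,\delta)$ the least rank of a finite-dimensional $C^*$-algebra $\mathcal B$ admitting unital completely positive (u.c.p.) maps $\phi:\mathcal D\to\mathcal B$ and $\psi:\mathcal B\to\mathcal D$ with $\|\psi\phi(a)-a\|<\delta$ for all $a\in\Omega$.
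The \textbf{topological entropy} \cite{Voi95} is
\[ \htop(\beta)=\sup_{\Omega,\delta}\ \limsup_{n\to\infty}\frac1n\log\rcp\big(\Omega\cup\beta\Omega\cup\cdots\cup\beta^{n-1}\Omega,\delta\big). \]

\subsection{Model sets}
Let $H$, $\tau$ and $W$ be as in the introduction.
We do not require $\tau$ to be injective.
Since rotation by $\tau(1)$ is minimal, there is $L\in\N$ such that any $L$ consecutive integers contain a point of $\Lambda(W)$.
Moreover, for every $q\in\N$ and every neighbourhood $O$ of $0$, there are infinitely many $k\in q\N$ with $\tau(k)\in O$.
The passage from densities to Haar measures is made by the estimate behind \cite[Thm.\ 1.1]{Dre26}.

\begin{lem}\label{lem: density}
If $C\subseteq H$ is closed, then $\limsup_{\ell\to\infty}\frac1\ell\#\{0\leq i<\ell:\tau(i)\in C\}\leq\nu(C)$.
\end{lem}
\begin{proof}
Apply unique ergodicity of the rotation to continuous functions which dominate the indicator of $C$ and have integral close to $\nu(C)$.
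\end{proof}

\section{The sequence of nullities}\label{sec: nullity}
Note that $c_0=0$, and that $c_n$ depends only on $x(1),\ldots,x(n-1)$.
The shape of the sequence $(c_n)$ was described by Powers and Price \cite{PP94}.
We prove the part that we need.

\begin{lem}\label{lem: nullity}
The following hold.
\begin{enumerate}
\item $c_{n+1}=c_n\pm1$.
\item If $0<c_n<c_{n-1}$, then $c_{n+1}=c_n-1$.
\item Let $x(1),\ldots,x(n-1)$ be given, with $c_n>0$. Then $c_{n+1}=c_n-1$ for at least one of the two values of $x(n)$.
\item If $x$ has period $P$, then $c_n\geq n-P$. If $x$ is aperiodic, then $c_n=0$ for infinitely many $n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $R_n\not\perp z^n$, then $R_{n+1}=\{u\in R_n:\langle u,z^n\rangle=0\}$, so $c_{n+1}=c_n-1$ and $R_{n+1}\subseteq V_n$.
If $R_n\perp z^n$, there is $u\in V_n$ with $\langle z^n,\cdot\rangle=\langle u,\cdot\rangle$ on $V_n$.
Then $R_{n+1}$ is spanned by $R_n$ and $z^n+u$, so $c_{n+1}=c_n+1$.

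The reflection $u\mapsto z^{n-1}\bar u$ preserves the form and $V_n$, hence also $R_n$.
It maps $z^n$ to $z^{-1}$.
We claim that
\begin{equation}\label{eq: reflection}
0\neq R_n\perp z^n\quad\Longrightarrow\quad R_n\not\subseteq V_{n-1}.
\end{equation}
Indeed, the hypothesis gives $R_n\perp z^{-1},\ldots,z^n$.
If $R_n\subseteq V_{n-1}$, it follows that $zR_n\subseteq R_n$, which is impossible for reasons of degree.

(2) Here $R_n\subseteq V_{n-1}$ by the proof of (1), so $R_n\not\perp z^n$ by \eqref{eq: reflection}.

(3) Suppose that $R_n\perp z^n$ for one value of $x(n)$.
By \eqref{eq: reflection} and reflection, $R_n$ contains some $u$ with $u_0=1$.
Changing $x(n)$ changes $\langle z^n,u\rangle$, so $R_n\not\perp z^n$ for the other value.

(4) If $x$ has period $P$, then $z^i+z^{i+P}\in R_n$ for $0\leq i<n-P$.
Now suppose that $c_n>0$ for all large $n$.
By (2), the sequence is eventually increasing, so there is $n$ with $0\neq R_n\subseteq R_{n+1}\subseteq\cdots$.
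Take $0\neq u\in R_n$.
For all $m'\geq m\geq n$ we have $z^{m-1}\bar u\in R_m\subseteq R_{m'}$.
Hence $\langle\bar u,z^j\rangle=0$ for all $j\in\Z$.
So $x$ satisfies a non-trivial linear recurrence over $\mathbb{F}_2$ on all of $\Z$, and is therefore periodic.
\end{proof}

\section{Topological entropy}\label{sec: top}
The lower bound in Theorem~\ref{thm: formula} combines two known devices.
The first is to remove anticommutation by tensoring, as in \cite{NST95}.
We tensor with a single irreducible representation, which is small when the nullity is large.
The second is Nayak's bound for quantum random access codes.
Write $\mathrm{h}(t)=\eta(t)+\eta(1-t)$.

\begin{thm}[Nayak \cite{Nay99}]\label{thm: nayak}
Let $0<\delta<1$ and let $b_1,\ldots,b_N$ be self-adjoint contractions in a finite-dimensional $C^*$-algebra $\mathcal E$.
Suppose that for each $\varepsilon\in\{\pm1\}^N$ there is a state $\rho_\varepsilon$ with $\varepsilon_i\rho_\varepsilon(b_i)\geq1-\delta$ for all $i$.
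Then
\[ \log\rank\mathcal E\geq N\big(\log2-\mathrm{h}(\delta/2)\big)-\log2. \]
\end{thm}

In its original form, the theorem says that encoding $N$ bits in $m$ qubits, so that each bit can be recovered with probability at least $p>\frac12$, requires $m\log2\geq N(\log2-\mathrm{h}(p))$.
To obtain the form above, embed $\mathcal E$ in $M_{2^m}$ with $2^m\leq2\rank\mathcal E$, and recover $\varepsilon_i$ by the measurement $\frac12(1\pm b_i)$.

\begin{proof}[Proof of Theorem~\ref{thm: formula}]
Let $\mathcal D=\bigotimes_i\A_{x_i}$ and $\beta=\bigotimes_i\alpha_{x_i}$.
Let $\mathcal D_n$ be the tensor product of the $r$ algebras $\A_n$, and put $C_n=\sum_ic_n(x_i)$.
By \eqref{eq: structure} we have $\rank\mathcal D_n=2^{(rn+C_n)/2}$, and the irreducible representations of $\mathcal D_n$ have dimension $2^{(rn-C_n)/2}$.

Let $\Omega\subseteq\mathcal D$ be finite and $\delta>0$.
For some $p$, each element of $\Omega$ is at distance less than $\delta/2$ from $\beta^{-p}\mathcal D_{2p+1}$.
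The conditional expectation onto $\beta^{-p}\mathcal D_{n+2p}$ and the inclusion show that
\[ \rcp(\Omega\cup\cdots\cup\beta^{n-1}\Omega,\delta)\leq\rank\mathcal D_{n+2p}. \]
This proves the upper bound.

For the lower bound, let $\Omega$ consist of the generators $s_0$ of the $r$ factors, and let $0<\delta<1$.
Then $\Omega\cup\cdots\cup\beta^{n-1}\Omega$ consists of the $N=rn$ generators $a_1,\ldots,a_N$ of $\mathcal D_n$.
Let $\pi:\mathcal D_n\to M_d$ be an irreducible representation, and put $y_i=a_i\otimes\pi(a_i)\in\mathcal D\otimes M_d$.
Any two of the $a_i$ commute or anticommute, so the $y_i$ are commuting self-adjoint unitaries.
Every non-empty product of distinct $y_i$ has trace zero.
Hence the projections $\prod_i\frac12(1+\varepsilon_iy_i)$ are non-zero, and for each $\varepsilon\in\{\pm1\}^N$ there is a state $\omega_\varepsilon$ with $\omega_\varepsilon(y_i)=\varepsilon_i$ for all $i$.

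Now let $\phi:\mathcal D\to\mathcal B$ and $\psi:\mathcal B\to\mathcal D$ be u.c.p.\ maps with $\|\psi\phi(a_i)-a_i\|<\delta$ for all $i$.
The elements $b_i=\phi(a_i)\otimes\pi(a_i)$ of $\mathcal B\otimes M_d$ and the states $\rho_\varepsilon=\omega_\varepsilon\circ(\psi\otimes\mathrm{id})$ satisfy $|\rho_\varepsilon(b_i)-\varepsilon_i|<\delta$.
Since $\rank(\mathcal B\otimes M_d)=d\rank\mathcal B$, Theorem~\ref{thm: nayak} yields
\[ \log\rank\mathcal B\geq N\big(\log2-\mathrm{h}(\delta/2)\big)-\log 2d=\frac{rn+C_n}{2}\log2-rn\,\mathrm{h}(\delta/2)-\log2. \]
Divide by $n$, take the upper limit and let $\delta\to0$.
\end{proof}

\section{Connes--St\o rmer entropy and windows}\label{sec: cs}
Fix a window $W$ and write $\Lambda=\Lambda(W)$.
We call $u,v\in V$ \textbf{compatible} if $(u\bar v)_j=0$ for all $j\in\Lambda$.
This relation is symmetric, because $\Lambda=-\Lambda$, and the condition is linear in each of $u$ and $v$.

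Let $x$ be a bitstream.
For integers $k_1<\cdots<k_m$ and $u,v\in V$, define the $m\times m$ matrix $\sigma^{u,v}$ by
\[ \sigma^{u,v}_{ab}=(-1)^{\langle z^{k_a}u,\,z^{k_b}v\rangle}. \]
We say that $k_1,\ldots,k_m$ is an \textbf{$\ell$-test} if the following hold for all $u,v\in V_\ell$.
\begin{enumerate}
\item[(T1)] If $u,v$ are compatible, then $\sigma^{u,v}_{ab}=1$ for all $a\neq b$.
\item[(T2)] If $u,v$ are not compatible, then the operator norm satisfies $\|\sigma^{u,v}\|\leq2^{\ell+1}m^{3/4}$.
\end{enumerate}
The bitstream is \textbf{saturated} for $W$ if it vanishes outside $\Lambda$ and, for all $\ell,q,m\in\N$, there is an $\ell$-test of length $m$ contained in $q\N$.

\subsection{The lower estimate}
\begin{prop}\label{prop: lower}
If $x$ vanishes outside $\Lambda$, then $\hcs(\alpha)\geq\underline{\kappa}(W)\log2$.
\end{prop}
\begin{proof}
Let $A\subseteq H$ be compact with $(A-A)\cap W=\emptyset$, and let $n\in\N$.
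Averaging over $\xi\in H$, we find $\xi$ such that $I=\{0\leq i<n:\tau(i)+\xi\in A\}$ has at least $n\nu(A)$ elements.
For $i,j\in I$ we have $i-j\notin\Lambda$, so $s_i$ and $s_j$ commute.
The algebra generated by the $s_i$ with $i\in I$ has $2^{\#I}$ atoms of equal trace.
By (E1) and (E3), $\sH(\A_1,\ldots,\alpha^{n-1}\A_1)\geq n\nu(A)\log2$.
\end{proof}

\subsection{The upper estimate}
Let $d_\ell$ be the largest dimension of a subspace of $V_\ell$ in which any two elements, distinct or not, are compatible.
We first bound $d_\ell$ in terms of the window, and then the entropy in terms of $d_\ell$.

\begin{lem}\label{lem: dimension}
We have $\limsup_{\ell\to\infty}d_\ell/\ell\leq\ol{\kappa}(W)$.
\end{lem}
\begin{proof}
Let $U\subseteq V_\ell$ be such a subspace of dimension $d_\ell$.
By Gaussian elimination, each of the sets
\[ P_\ell=\{\deg u:0\neq u\in U\},\qquad Q_\ell=\{\ord u:0\neq u\in U\} \]
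has $d_\ell$ elements.
The leading exponent of $u\bar v$ is $\deg u-\ord v$.
Compatibility therefore implies that $\tau(P_\ell)-\tau(Q_\ell)$ is disjoint from $W$.

Let $\lambda$ be the upper limit in question, and assume that $\lambda>0$.
Pass to a subsequence along which $d_\ell/\ell\to\lambda$ and the sets $\tau(P_\ell)$ and $\tau(Q_\ell)$ converge in the Hausdorff metric to compact sets $A$ and $B$.
As $W$ is open, $(A-B)\cap W=\emptyset$.
Any closed neighbourhood $C$ of $A$ eventually contains $\tau(P_\ell)$, so $\lambda\leq\nu(C)$ by Lemma~\ref{lem: density}.
Shrinking $C$ gives $\lambda\leq\nu(A)$, and in the same way $\lambda\leq\nu(B)$.
\end{proof}

In \cite{NST95}, entropy vanishes because averages of many anticommuting translates of a word have small norm.
In our situation the averages of translates need not be small.
However, the product of two of them is small unless the words are compatible.

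\begin{lem}\label{lem: test}
Fix $\ell$.
For each $m$, let $k_1<\cdots<k_m$ be an $\ell$-test (depending on $m$), and put
\[ \Gamma_m=\sup_\varphi\frac1m\sum_{a=1}^mS\big(\varphi\circ\alpha^{k_a}|_{\A_\ell}\big), \]
where $\varphi$ ranges over the states of $\A$.
Then $\limsup_{m\to\infty}\Gamma_m\leq d_\ell\log2$.
\end{lem}
\begin{proof}
Suppose that for some $\delta>0$ and infinitely many $m$ there is a state $\varphi_m$ for which the average is at least $d_\ell\log2+3\delta$.
We consider only these $m$.
Since $S\leq\ell\log2$ on the states of $\A_\ell$, at least $\delta m/(\ell\log2)$ of the terms are at least $d_\ell\log2+2\delta$.
Cover the state space of $\A_\ell$ by finitely many convex sets on each of which $S$ varies by less than $\delta$.
By the pigeonhole principle, there are $\theta>0$ and sets $E_m\subseteq\{1,\ldots,m\}$ with $\#E_m\geq\theta m$ such that the states $\varphi_m\circ\alpha^{k_a}|_{\A_\ell}$ ($a\in E_m$) lie in one of these convex sets and satisfy $S\geq d_\ell\log2+2\delta$.
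Hence the u.c.p.\ maps
\[ \Phi_m=\frac1{\#E_m}\sum_{a\in E_m}\alpha^{k_a}:\A_\ell\to\A \]
satisfy
\begin{equation}\label{eq: large entropy}
S(\varphi_m\circ\Phi_m)\geq d_\ell\log2+\delta.
\end{equation}

Let $u,v\in V_\ell$.
If they are compatible, then (T1) gives $\|[\Phi_m(w_u),\Phi_m(w_v)]\|\leq2/\#E_m$.
If they are not, we write
\[ \Phi_m(w_u)\Phi_m(w_v)=\frac1{(\#E_m)^2}\sum_{a,b\in E_m}\alpha^{k_b}(w_v)\,\sigma^{u,v}_{ab}\,\alpha^{k_a}(w_u). \]
The sum is the product of a row of unitaries, a submatrix of the transpose of $\sigma^{u,v}$, and a column of unitaries.
The row and the column both have norm $\sqrt{\#E_m}$.
By (T2),
\[ \|\Phi_m(w_u)\Phi_m(w_v)\|\leq\frac{\|\sigma^{u,v}\|}{\#E_m}\leq\frac{2^{\ell+1}}{\theta\,m^{1/4}}\xrightarrow{m\to\infty}0. \]

The maps $\Phi_m$ define a u.c.p.\ map $\Phi:\A_\ell\to\ell^\infty(\A)/c_0(\A)$.
We have shown that $\Phi(w_u)$ and $\Phi(w_v)$ commute if $u,v$ are compatible, and have product zero otherwise.
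Self-adjoint elements with product zero also commute, so the range of $\Phi$ generates a commutative unital $C^*$-algebra $\mathcal C$.
The limit of the $\varphi_m$ along a free ultrafilter defines a state $\omega$ on $\mathcal C$.
By \eqref{eq: large entropy} and continuity, $S(\omega\circ\Phi)\geq d_\ell\log2+\delta$.
As $\omega$ is a limit of convex combinations of characters and $S$ is convex, some character $\chi$ of $\mathcal C$ satisfies $S(\chi\circ\Phi)>d_\ell\log2$.

On the other hand, let $\Sigma=\{u\in V_\ell:\chi(\Phi(w_u))\neq0\}$.
For $u,v\in\Sigma$ we have $\chi(\Phi(w_u)\Phi(w_v))\neq0$, so $u$ and $v$ are compatible.
The same then holds in the span of $\Sigma$, whence $\#\Sigma\leq2^{d_\ell}$.
The density of $\chi\circ\Phi$ is $\sum_{u\in\Sigma}\chi(\Phi(w_u))w_u$, which has norm at most $2^{d_\ell}$.
Thus $S(\chi\circ\Phi)\leq d_\ell\log2$, a contradiction.
\end{proof}

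\begin{prop}\label{prop: upper}
If $x$ is saturated for $W$, then $\hcs(\alpha)\leq\ol{\kappa}(W)\log2$.
\end{prop}
\begin{proof}
Let $p\leq\ell$ and $q=\ell-p+1$, so that $\alpha^j\A_p\subseteq\A_\ell$ for $0\leq j<q$.
For a state $\varphi$, write $S_i(\varphi)=S(\varphi\circ\alpha^{iq}|_{\A_\ell})$.
By (E1), (E2) and Lemma~\ref{lem: relative entropy},
\[ \sH(\A_p,\alpha\A_p,\ldots,\alpha^{nq-1}\A_p)\leq\sH(\A_\ell,\alpha^q\A_\ell,\ldots,\alpha^{(n-1)q}\A_\ell)\leq\sup_\varphi\sum_{i=0}^{n-1}S_i(\varphi). \]
For each $m$ choose an $\ell$-test $k_1<\cdots<k_m$ in $q\N$, and let $\Gamma_m$ be as in Lemma~\ref{lem: test}.
Applying the definition of $\Gamma_m$ to the states $\varphi\circ\alpha^{iq}$, and using $S\geq0$, we get
\[ \sum_{i=0}^{n-1}S_i(\varphi)\leq\sum_{i=-k_m/q}^{n-1}\frac1m\sum_{a=1}^mS_{i+k_a/q}(\varphi)\leq\Big(n+\frac{k_m}{q}\Big)\Gamma_m. \]
Letting $n\to\infty$ gives $\sH(\A_p;\alpha)\leq\Gamma_m/q$ for every $m$.
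By Lemma~\ref{lem: test},
\[ \sH(\A_p;\alpha)\leq\frac{d_\ell}{\ell-p+1}\log2. \]
Now let $\ell\to\infty$ and apply Lemma~\ref{lem: dimension} and (E4).
\end{proof}

\subsection{A path of windows}
Let $H=\T$, so that $\tau(n)=n\vartheta$ for some irrational $\vartheta$.
For $t\in(0,1]$, let
\[ W(t)=\Big(\frac{1-t}{2},\frac{1+t}{2}\Big)\subseteq\T. \]
This is a window with $\nu(W(t))=t$.

\begin{proof}[Proof of Theorem~\ref{thm: window}]
The inequalities are Propositions~\ref{prop: lower} and~\ref{prop: upper}.
It remains to compute the two constants for $W(t)$.
The set $A=[0,\frac{1-t}2]$ shows that $\underline{\kappa}(W(t))\geq\frac{1-t}2$.
Conversely, the inequality of Raikov and Kneser \cite{Kne56} states that
\[ \nu(A-B)\geq\min\{1,\nu(A)+\nu(B)\} \]
for non-empty compact $A,B\subseteq\T$.
If $A-B$ is disjoint from $W(t)$, then $\nu(A-B)\leq1-t<1$, and so $\nu(A)+\nu(B)\leq1-t$.
Hence $\ol{\kappa}(W(t))\leq\frac{1-t}2$.
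\end{proof}

\begin{cor}\label{cor: all windows}
For every $h\in[0,\frac12\log2]$ there is a window all of whose saturated bitstreams satisfy $\hcs(\alpha_x)=h$.
If $h<\frac12\log2$, one can take $H=\T$.
\end{cor}
\begin{proof}
The path $t\mapsto W(t)$ covers all values in $[0,\frac12\log2)$.
For the endpoint take $H=\Z/2\Z$ and $W=\{1\}$, where $\underline{\kappa}(W)=\ol{\kappa}(W)=\frac12$.
\end{proof}

\section{The construction}\label{sec: construction}
\subsection{Saturated bitstreams with prescribed nullities}
\begin{prop}\label{prop: construction}
Let $W$ be a window, $r\in\N$ and $\gamma\in[0,1]$.
There are aperiodic bitstreams $x_1,\ldots,x_r$, saturated for $W$, such that for each $i$
\[ \limsup_{n\to\infty}\frac{c_n(x_i)}n=\limsup_{n\to\infty}\frac{c_n(x_1)+\cdots+c_n(x_r)}n=\gamma. \]
If $H=\T$, the bitstreams can be chosen so that each of them also satisfies
\begin{equation}\label{eq: anticommute}
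\text{for all }0\neq u\in V\text{ and }q\in\N,\quad\langle z^ku,u\rangle=1\text{ for infinitely many }k\in q\N.
\end{equation}
\end{prop}
\begin{proof}
Write $\Lambda=\Lambda(W)$, and let $L$ be such that any $L$ consecutive integers meet $\Lambda$.
We define the values $x(1),x(2),\ldots$ of a bitstream in this order, always with $x(n)=0$ for $n\notin\Lambda$.

At most positions we apply the following \textit{greedy rule}.
If $n\in\Lambda$ and $c_n>0$, choose $x(n)$ with $c_{n+1}=c_n-1$, which is possible by Lemma~\ref{lem: nullity}(3).
Otherwise put $x(n)=0$.
By Lemma~\ref{lem: nullity}(1) and (2), the sequence $(c_n)$ rises from $0$ in steps of one, and once it has started to fall it falls all the way to $0$.
A rise stops as soon as it reaches a point of $\Lambda$ at which the greedy rule is applied.
We conclude:
\begin{itemize}
\item[($*$)] Suppose that $c_{n_0}=0$, and that any $G$ consecutive integers greater than $n_0$ contain a point of $\Lambda$ at which the greedy rule is applied. Then $c_n\leq G$ for all $n\geq n_0$, and $c_n=0$ infinitely often.
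\end{itemize}
We use three kinds of steps.
Each begins at an index $n_0$ with $c_{n_0}=0$, where $x$ is already defined on $(-n_0,n_0)$, and ends at an index with the same properties.

\smallskip
\underline{Waiting.}
Apply the greedy rule, and stop at a zero of $(c_n)$ which is as large as we wish.
By ($*$), we have $c_n\leq L$ throughout.

\smallskip
\underline{Step A: inserting a test.}
Let $\ell,q,m$ be given, and assume that $n_0\geq\ell$.
Put $J=\Lambda\cap(-\ell,\ell)$.
Since $W$ is open, there is a neighbourhood $O$ of $0$ with $\tau(J)+O-O\subseteq W$.
Choose $k_1<\cdots<k_m$ in $q\N$ with $\tau(k_a)\in O$ and $k_{a+1}>2k_a+n_0+2\ell+L$.
Then the intervals $k_a-k_b+(-\ell,\ell)$ with $a>b$ lie to the right of $n_0$, and any two of them are separated by at least $L$ integers.
Moreover, $k_a-k_b+J\subseteq\Lambda$.
For $a>b$ and $|j|<\ell$ we put
\[ x(k_a-k_b+j)=\begin{cases}\xi_{ab}(j)&\text{if }j\in J,\\0&\text{otherwise,}\end{cases} \]
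where the bits $\xi_{ab}(j)$ are still to be chosen.
By \eqref{eq: form} and the symmetry of $x$ and $J$, for $u,v\in V_\ell$ and $a>b$ we have
\[ \langle z^{k_a}u,z^{k_b}v\rangle=\sum_{j\in J}(u\bar v)_j\,\xi_{ab}(j),\qquad\langle z^{k_b}u,z^{k_a}v\rangle=\sum_{j\in J}(u\bar v)_j\,\xi_{ab}(-j). \]
So (T1) holds for every choice of the bits.

Choose the bits independently and uniformly at random, and let $u,v\in V_\ell$ be incompatible.
Each off-diagonal entry of $\sigma=\sigma^{u,v}$ is then a uniform sign, and entries which belong to different unordered pairs $\{a,b\}$ are independent.
In the estimate
\[ \|\sigma\|^4\leq\operatorname{Tr}\big((\sigma\sigma^{T})^2\big)=\sum_{a,b,c,d}\sigma_{ab}\sigma_{cb}\sigma_{cd}\sigma_{ad}, \]
the terms with four distinct indices have mean zero, and there are at most $6m^3$ other terms.
Summing over at most $4^\ell$ pairs $(u,v)$, we find a choice of the bits with $\|\sigma^{u,v}\|^4\leq6\cdot4^\ell m^3$ for all incompatible pairs.
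This implies (T2).

At all other positions we apply the greedy rule, and we stop at the first zero of $(c_n)$ after the last interval.
Any $2\ell+2L$ consecutive integers contain $L$ consecutive integers outside the intervals.
So ($*$) gives $c_n\leq2\ell+2L$ throughout this step.

If $H=\T$, we also use the following variant, for given $\ell$, $q$ and $0\neq u\in V_\ell$.
As $\tau(q\N)$ is dense, there is $k\in q\N$ with $k>n_0+\ell$ and $k+\deg(u\bar u)\in\Lambda$.
Put $x=1$ at $k+\deg(u\bar u)$ and $x=0$ on the rest of $k+(-\ell,\ell)$, and proceed greedily elsewhere, up to the first zero of $(c_n)$ after this interval.
Then $\langle z^ku,u\rangle=1$ by \eqref{eq: form}, and again $c_n\leq2\ell+2L$.

\smallskip
\underline{Step B: a periodic stretch.}
Let $\gamma'\in[0,1)$ be given, and assume that $n_0\geq1$.
Put $F=\{|i|<n_0:x(i)=1\}\subseteq\Lambda$ and choose an integer $K>1/(1-\gamma')$.
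Take $P>2n_0$ with $\tau(P)$ so close to $0$ that $F+kP\subseteq\Lambda$ for $k=0,\ldots,K$.
The indicator $y$ of $F+P\Z$ is a bitstream of period $P$.
It agrees with $x$ on $(-n_0,n_0)$ and vanishes on $[0,KP]\setminus\Lambda$.
By Lemma~\ref{lem: nullity}(4), $c_{KP}(y)\geq(K-1)P>\gamma'KP$.

Let $n_1\in[n_0,KP]$ be the least index in this range with $c_{n_1}(y)\geq\gamma'n_1$.
Put $x=y$ on $[n_0,n_1)$, and then apply the greedy rule until $(c_n)$ reaches $0$.
We have $c_{n_1}\leq\gamma'n_1+1$, and after $n_1$ the sequence rises at most $L$ more times before it falls to $0$.
Hence
\[ c_{n_1}\geq\gamma'n_1,\qquad\text{and}\qquad c_n\leq\gamma'n+L+1\ \text{ throughout this step.} \]

\smallskip
\underline{Assembling the steps.}
List all triples $(\ell,q,m)$ and, if $H=\T$, also all triples $(\ell,q,u)$ with $0\neq u\in V_\ell$, in a sequence in which each occurs infinitely often.
Let $\ell_j$ be the first entry of the $j$-th triple.
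In round $j$ we treat $x_1,\ldots,x_r$ one after the other.
For $x_i$, we first wait until its index exceeds $j(2\ell_j+2L)$ and all indices reached so far by any of the bitstreams.
We then perform Step A, or its variant, for the $j$-th triple, followed by Step B with $\gamma'=\frac{j}{j+1}\gamma$.

The resulting bitstreams are saturated.
They satisfy \eqref{eq: anticommute} if $H=\T$, since $\langle z^ku,u\rangle$ does not change when $u$ is multiplied by a power of $z$.
They are aperiodic by Lemma~\ref{lem: nullity}(4), as $c_n(x_i)=0$ infinitely often.
We have $c_n\leq n/j$ during Step A of round $j$, and $c_n\leq L$ while waiting.
Together with the bounds for Step B, this gives $\limsup_nc_n(x_i)/n=\gamma$.
Finally, Steps A and B of different bitstreams occupy disjoint ranges of indices.
So for every $n$, all but at most one of the numbers $c_n(x_i)$ are at most $L$.
This gives the statement about their sum.
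\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm: range}]
Let $x$ be aperiodic.
By (E2), (E3), \eqref{eq: structure} and Lemma~\ref{lem: nullity}(4),
\[ \sH(\A_p;\alpha_x)\leq\liminf_{n\to\infty}\frac1n\log\rank\A_{n+p-1}=\tfrac12\log2 \]
for every $p$.
So $\hcs(\alpha_x)\leq\frac12\log2$ by (E4).
Since $0\leq c_n\leq n$, Theorem~\ref{thm: formula} gives $\frac12\log2\leq\htop(\alpha_x)\leq\log2$.

Conversely, let $(h,h')$ be a point of the rectangle, and write $h'=\frac{1+\gamma}2\log2$ with $\gamma\in[0,1]$.
Take the window which Corollary~\ref{cor: all windows} provides for $h$, and apply Proposition~\ref{prop: construction} with $r=1$.
The resulting aperiodic bitstream is saturated, so $\hcs(\alpha_x)=h$.
By Theorem~\ref{thm: formula}, $\htop(\alpha_x)=h'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: additivity}]
Apply Proposition~\ref{prop: construction} with any window and $\gamma=1$, and let $\alpha_i=\alpha_{x_i}$.
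By Theorem~\ref{thm: formula}, each $\alpha_i$ has topological entropy $\log2$, while their tensor product has topological entropy $\frac{r+1}2\log2$.
\end{proof}

\begin{rem}
In these examples the upper limit in the definition of $\htop$ is not a limit.
For $\Omega=\{s_0\}$ and small $\delta$, the proof of Theorem~\ref{thm: formula} shows that the upper limit is close to $\log2$, whereas the lower limit is at most $\frac12\log2$.
Additivity fails because the factors approach their upper limits at different times.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm: sinai}]
By Corollary~\ref{cor: all windows} and Proposition~\ref{prop: construction}, there is an aperiodic bitstream $x$ which satisfies \eqref{eq: anticommute} and has $\hcs(\alpha_x)=h$.
Let $\alpha=\alpha_x$, let $b\in\mathcal R\setminus\C1$ be self-adjoint, and put $\beta_v=\tr(bw_v)$.
There is $u\neq0$ with $\beta_u\neq0$.
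Take $\ell$ so large that $u\in z^{-\ell}V_{2\ell+1}$, and let
\[ b_\ell=\sum_{v\in z^{-\ell}V_{2\ell+1}}\beta_vw_v. \]
This is a conditional expectation of $b$, so $\|b_\ell\|\leq\|b\|$, and $\|b-b_\ell\|_2\to0$ as $\ell\to\infty$.
For $k>2\ell$ we have
\[ [\alpha^k(b_\ell),b_\ell]=\sum_{v,v'\in z^{-\ell}V_{2\ell+1}}\beta_v\beta_{v'}\big(1-(-1)^{\langle z^kv,v'\rangle}\big)\,w_{z^kv}w_{v'}, \]
and the products $w_{z^kv}w_{v'}$ in this sum are orthonormal.
Whenever $\langle z^ku,u\rangle=1$, it follows that
\[ \|[\alpha^k(b),b]\|_2\geq2\beta_u^2-4\|b\|\,\|b-b_\ell\|_2. \]
By \eqref{eq: anticommute}, this happens for infinitely many $k\in q\N$.
Letting $\ell\to\infty$, we obtain
\[ \limsup_{n\to\infty}\|[\alpha^{qn}(b),b]\|_2\geq2\beta_u^2>0.\qedhere \]
\end{proof}

\end{document}
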